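\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thurstonthm}{Thurston's Theorem}
\newtheorem*{levythm}{Levy's Criterion}
\numberwithin{equation}{section}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\poly}{{\operatorname{poly}}}

\begin{document}

\title[The complexity of equivalence to a rational map]{Thurston equivalence to a rational map is in PSPACE, and to a polynomial is in P}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that polynomial space suffices to decide whether a postcritically finite branched covering of the sphere is Thurston equivalent to a rational map. For topological polynomials the question is decided in polynomial time. Both bounds are uniform in the degree and in the number of postcritical points.
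\end{abstract}

\maketitle

\section{Introduction}

This paper gives complexity bounds for the recognition of rational maps among branched coverings of the sphere. Bonnot, Braverman and Yampolsky \cite{BBY} proved that the following problem is decidable.

\medskip
\noindent
{\bf Problem: Equivalence to a Rational Map.}
{\sl The input is a piecewise linear Thurston mapping $f$, written with $N$ bits. Is $f$ Thurston equivalent to a rational map?}

\medskip
\noindent
Their algorithm runs two exhaustive searches, for an obstruction and for an equivalence. One of them must stop, but the proof does not say when. We prove:

\begin{thm}\label{main}
Equivalence to a rational map is decidable in space polynomial in $N$, and hence in time $2^{N^{O(1)}}$.
\end{thm}

\begin{thm}\label{mainpoly}
If $f$ is a topological polynomial, the problem is decidable in time polynomial in $N$. When the answer is negative, the algorithm outputs a Levy cycle.
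\end{thm}

The exponents are absolute constants. In \S\ref{sec-remarks} we also show that Thurston equivalence of two unobstructed maps with hyperbolic orbifolds is decidable in polynomial space. We do not prove a polynomial time bound for general Thurston mappings.

Decidability has been extended a long way since \cite{BBY}: by Selinger and Yampolsky \cite{SY}, and then to the equivalence of arbitrary Thurston mappings by Bartholdi and Dudko \cite{BD} and by Rafi, Selinger and Yampolsky \cite{RSY}. Floyd, Parry and Pilgrim \cite{FPP} gave a quantitative algorithm for nearly Euclidean maps, which have four postcritical points. The work closest to Theorem~\ref{mainpoly} is the tree lifting algorithm of Belk, Lanier, Margalit and Winarski \cite{BLMW}. It finds the Hubbard tree or the canonical obstruction of a topological polynomial, and its authors ask how fast the lifting contracts. Wang and Zhang \cite{WZ} proved that curves simplify exponentially fast under pullback by a polynomial, with constants depending on the polynomial. In degree one, the analogous problem of Nielsen--Thurston classification has a uniformly polynomial solution due to Baroni \cite{Bar}. We know of no earlier complexity bound for all Thurston mappings, or for all topological polynomials.

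The proof of Theorem~\ref{main} makes the short curve argument of Douady and Hubbard \cite{DH} effective. In the proof of Theorem~\ref{mainpoly} we lift systems of arcs which are dual to the trees of \cite{BLMW}. The idea of playing the number of parallel lifts against an intersection number goes back to Pilgrim and Tan \cite{PT}.

\section{Thurston mappings}

\subsection{Curves and obstructions}
A {\it Thurston mapping} is an orientation-preserving branched covering $f:S^2\to S^2$ of degree $d\ge2$ whose postcritical set $P$ is finite. We put $n=|P|$ and call the points of $P$ {\it marked}. All isotopies are relative to $P$. Two such maps $f,g$ are {\it Thurston equivalent} if $\phi_0\circ f=g\circ\phi_1$ for a pair of isotopic orientation-preserving homeomorphisms which carry $P$ to the postcritical set of $g$. For the orbifold of $f$, see \cite{DH}.

A {\it curve} is an isotopy class of simple closed curves in $S^2-P$ with at least two marked points on each side. We write $i(\cdot,\cdot)$ for the geometric intersection number. A {\it multicurve} is a set of disjoint curves; it has at most $n-3$ elements. A {\it lift} of a curve $\delta$ is a component of $f^{-1}(\delta)$ which is again a curve. Set
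\[
M_{\gamma\delta}=\sum_{\delta'}\frac1{\deg(f:\delta'\to\delta)},
\]
the sum being over the lifts $\delta'$ of $\delta$ isotopic to $\gamma$. A multicurve $\Gamma$ is {\it stable} if it contains the lifts of its elements. It is an {\it obstruction} if, in addition, the matrix $M_\Gamma=(M_{\gamma\delta})_{\gamma,\delta\in\Gamma}$ has spectral radius at least $1$.

\begin{thurstonthm}[\cite{DH}]
A Thurston mapping with hyperbolic orbifold is equivalent to a rational map if and only if it has no obstruction.
\end{thurstonthm}

We call $f$ a {\it topological polynomial} if $f^{-1}(\infty)=\{\infty\}$ for some point $\infty$, and then write $\CC=S^2-\{\infty\}$. A {\it Levy cycle} is a cyclically ordered multicurve in which each curve has a lift of degree one isotopic to the preceding curve.

\begin{levythm}[\cite{BFH}, {\cite[Theorem 10.3.8]{Hub}}]
A postcritically finite topological polynomial is equivalent to a polynomial if and only if it has no Levy cycle.
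\end{levythm}

\subsection{The input}
As in \cite{BBY}, maps are piecewise linear with rational vertices. Specifically, $S^2$ is the boundary of the standard octahedron. The input lists the triangles of a triangulation, an affine map of each triangle into a face, and the points of $P$. Its bit length is $N$, so that $d,n\le N$. The symbol $\poly$ stands for a quantity bounded by a polynomial in $N$ which does not depend on $f$. Polygonal arcs can be drawn, overlaid and pulled back by $f$ in polynomial time.

\section{Outline of the proofs}

For $n\ge4$ we construct two algorithms.
\begin{itemize}
\item[$A_1$] is nondeterministic and uses polynomial space. If $f$ has a hyperbolic orbifold, then $A_1$ has an accepting computation exactly when $f$ has an obstruction.
\item[$A_2$] is deterministic and runs in polynomial time. If $f$ is a topological polynomial, then $A_2$ outputs a Levy cycle or correctly reports that none exists.
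\end{itemize}

The algorithm $A_1$ repeatedly rewrites $f$ in new coordinates, keeping only the current description. The Thurston iteration shows that an obstruction can be reached through short descriptions, however many steps this takes. The algorithm $A_2$ looks for arcs which reproduce exponentially under lifting. These avoid all Levy cycles, and we show that enough of them appear within polynomially many lifts.

\begin{proof}[Proof of Theorems \ref{main} and \ref{mainpoly}, given $A_1$ and $A_2$]
If $n\le3$, the Teichm\"uller space is a point and the answer is positive. Let $n\ge4$. Theorem~\ref{mainpoly} follows from $A_2$ and Levy's Criterion.

The orbifold is computed from the action of $f$ on its critical and marked points. If it is not hyperbolic, its signature is $(2,2,2,2)$, and $f$ lifts to the torus doubly covering $S^2$ with branching over $P$. By \cite[\S9]{DH}, $f$ is then equivalent to a rational map if and only if the action of the lift on first homology is scalar or has non-real eigenvalues. This is checked in polynomial time. If the orbifold is hyperbolic, we use $A_1$, Thurston's Theorem, and the theorem of Savitch \cite{Sav} that nondeterministic polynomial space equals deterministic polynomial space.
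\end{proof}

\section{Some topological preliminaries}

\subsection{Compressed words and curves}
A {\it straight-line program} defines a word by a list of rules, each of which names a letter or concatenates two earlier words. The {\it size} of a word will mean the size of a program for it. A word of size $s$ has length at most $2^s$. We use two standard facts. In both, the running time is also polynomial in the size of the alphabet or triangulation.

\begin{itemize}
\item[(C1)] For words given by programs, one can compute in polynomial time letter counts, subwords, powers, longest common prefixes, and free and cyclic reductions. One can also test equality and conjugacy in a free group \cite{Loh,Sch}.
\item[(C2)] Let a system of disjoint simple arcs and closed curves be given by its normal coordinates in a triangulation, written in binary. One can compute in polynomial time the normal coordinates of its distinct components, and programs for their edge-crossing sequences \cite{SSS,EN}.
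\end{itemize}

Fix a polygonal triangulation $\Delta$ of $S^2$ with vertex set $P$, constructed in polynomial time. Curves, and arcs between marked points, are stored by their normal coordinates in $\Delta$, which determine and are determined by the isotopy class. Put $\|\alpha\|=1+i(\alpha,\Delta)$.

\begin{lem}\label{compute}
The components $\alpha'$ of the preimage of an arc or curve $\alpha$, with their endpoints or degrees, can be found in time polynomial in $N$ and $\log\|\alpha\|$. Those which are curves, or arcs between marked points, satisfy $\|\alpha'\|\le\poly\cdot\|\alpha\|$. The boundary of a regular neighborhood of a system of disjoint arcs can also be found in polynomial time.
\end{lem}

\begin{proof}
By (C2), $\alpha$ is a compressed path in the graph dual to $\Delta$. Make $d$ copies of every rule, one for each starting sheet. This gives programs for the lifted paths in the graph dual to $f^{-1}(\Delta)$. Replace each edge of the latter graph by its crossing sequence with $\Delta$, which has length $\poly$. This proves the estimate. Now reduce the word. For an arc, also delete the initial and final segments which wind around its endpoints; they are found by comparison with powers of the loops around those points. Counting letters gives the coordinates.

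The cyclic order of disjoint arcs at a vertex is found by comparing their crossing sequences up to the first difference. The boundary curves of a neighborhood are then concatenations of the arcs with short paths around vertices, and are reduced in the same way.
\end{proof}

\subsection{Frames and recursions}
Let $F=\langle x_1,\dots,x_n\mid x_1\cdots x_n\rangle$. A {\it frame} is an isomorphism $F\to\pi_1(S^2-P,*)$ given by the loops around $n$ disjoint arcs from a base point $*$ to the marked points. An automorphism of $F$ is {\it admissible} if it takes every $x_i$ to a conjugate of some $x_j$. By the Dehn--Nielsen--Baer theorem \cite[Theorem 8.8]{FM}, the admissible automorphisms are exactly the changes of frame. The size of an automorphism $\varphi$ is the total size of the words $\varphi^{\pm1}(x_i)$.

Choose a frame, and paths from $*$ to its $d$ preimages. Lifting a loop and closing up its lifts with these paths defines the {\it recursion} of $f$, a homomorphism
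\[
\Psi:F\to F\wr S_d=F^d\rtimes S_d .
\]
The $d$ coordinates of $\Psi(g)$ are the {\it sections} of $g$. The size of $\Psi$ is the total size of the elements $\Psi(x_i)$. The other recursions of $f$ are precisely
\begin{equation}\label{move}
\Psi'(g)=c^{-1}\,\varphi^{-1}\big(\Psi(\varphi(g))\big)\,c,
\qquad \varphi\text{ admissible},\quad c\in F\wr S_d,
\end{equation}
where $\varphi^{-1}$ acts on each coordinate. Two Thurston mappings are equivalent if and only if they have a recursion in common \cite{Kam}, \cite[\S6.5]{Nek}. As in Lemma~\ref{compute}, programs for the sections of $g$ are computed in polynomial time from programs for $g$ and $\Psi$. So \eqref{move}, and the admissibility of $\varphi$, can be verified in polynomial time.

\begin{lem}\label{conj}
If two recursions of size at most $s$ are conjugate by an element of $F\wr S_d$, then they are conjugate by an element of size polynomial in $s$.
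\end{lem}

\begin{proof}
Fix the permutation part of a conjugator. The action on sheets is transitive, so each coordinate of the conjugator is obtained from the first one, $g$, by multiplying on both sides by sections of words of length less than $d$. The remaining conditions have the form $g^{-1}u_ig=v_i$, where $u_i$ and $v_i$ are sections of Schreier generators of the stabilizer of a sheet. These have polynomial size.

We may suppose $u_1\neq1$. After conjugating by prefixes of the reduced words, we may also suppose that $u_1=v_1$ is cyclically reduced. Then $g=w^j$, where the root $w$ of $u_1$ is a prefix of $u_1$. If every $u_i$ commutes with $w$, take $j=0$. Otherwise $|j|$ is at most linear in the total length of the words. In either case $w^j$ has polynomial size by (C1).
\end{proof}

\subsection{Spiders}
A {\it spider} consists of $n-1$ disjoint arcs, its {\it legs}, from one marked point to all the others. Its complement is a disk. A spider gives a frame whose arcs follow the legs, and the base point can be carried anywhere in this disk. A loop which crosses the spider once is a word of length at most $2n$ in this frame.

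\begin{lem}\label{spiders}
\begin{itemize}
\item[(a)] If $i(S,S')\le L$, with $L\ge2$, then the frames of the spiders $S$ and $S'$ differ by an automorphism of size polynomial in $n$ and $\log L$.
\item[(b)] For every spider $S$ there is a spider $S^\flat$, each leg of which follows a path of at most $2dn$ edges of $f^{-1}(S)$, with the following property. If $i(S,S^\flat)\le L$, then $f$ has a recursion in the frame of $S$ of size polynomial in $d$, $n$ and $\log L$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Put the spiders in minimal position, and take the base point close to a marked point. Complete $S$ to a triangulation. By (C2), the crossing sequence of a leg of $S'$ with $S$ has size polynomial in $n$ and $\log L$. Each generator of the frame of $S'$ is made of $O(n)$ pieces, which either follow a leg of $S'$ or turn around a marked point. This bounds the size of the automorphism, and by symmetry that of its inverse.

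(b) The graph $f^{-1}(S)$ is connected, and its vertices include $P$. Choose a spanning tree. Starting at one marked point, draw $n-1$ nested arcs along the boundary of a thin neighborhood of the tree, and stop each arc when it first reaches its own marked point. They form $S^\flat$.

A loop crossing $S$ once lifts to paths which pass from one face of $f^{-1}(S)$ to another through a single edge. Such a path can be chosen to cross $S^\flat$ at most $2n$ times. Take the connecting paths in the complement of $S^\flat$. Then the sections of the generators have polynomial length in the frame of $S^\flat$. Rewrite them in the frame of $S$ by (a).
\end{proof}

\section{Algorithm $A_1$: reaching an obstruction in polynomial space}
\label{sec-space}

In this section the orbifold of $f$ is hyperbolic.

\subsection{The Thurston iteration}
A point $X$ of the Teichm\"uller space of $(S^2,P)$ gives a hyperbolic metric on $S^2-P$, with length function $\ell_X$. We call $X$ {\it $\epsilon$-thick} if all curves have length at least $\epsilon$. Let $\sigma$ be the pullback map of $f$. We use the following results.

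\begin{itemize}
\item[(H1)] The map $\sigma$ does not increase the Teichm\"uller distance \cite{DH}. At distance at most $\frac12\log K$, lengths differ by a factor at most $K$ (Wolpert's lemma, see \cite{FM}).
\item[(H2)] An orbit of $\sigma$ which stays $\epsilon$-thick for some $\epsilon>0$ converges to the unique fixed point of $\sigma$, and then $f$ is equivalent to a rational map \cite[Proposition 5.1 and Theorem 7.3]{DH}.
\item[(H3)] There are absolute constants $\epsilon_0\in(0,1)$ and $C_0$ as follows. Closed geodesics shorter than $\epsilon_0$ are multiples of simple ones, which are pairwise disjoint. Let $Y$ be obtained from a hyperbolic surface $X$ by removing $p$ points, let $\gamma$ be a simple closed geodesic on $X$, and let $L\le\epsilon_0$. If $\gamma_i$ are the geodesics of $Y$ which are shorter than $L$ and homotopic to $\gamma$ in $X$, then \cite[Theorem 7.1]{DH}
\[
1/\ell_X(\gamma)\le\sum_i1/\ell_Y(\gamma_i)+C_0(p+1)/L.
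\]
\item[(H4)] By the collar lemma, $i(\gamma,\delta)\le\ell_X(\delta)\,e^{\ell_X(\gamma)/2}$ for all curves $\gamma,\delta$.
\end{itemize}

Let $X_0$ be the structure obtained by projecting the octahedron radially to the round sphere. Put $X_k=\sigma^k(X_0)$ and $\ell_k=\ell_{X_k}$. The map $f$ has dilatation at most $K$ on $X_0$, where $2\le K\le2^\poly$. By (H1), $X_k$ and $X_{k+1}$ are within distance $\frac12\log K$ for all $k$. The marked points are $2^{-\poly}$ apart, so $X_0$ is $2^{-\poly}$-thick.

\begin{prop}\label{thick}
There is $\epsilon=2^{-\poly}$ such that for every $k$ one of the following holds: $X_k$ is $\epsilon$-thick, or for some $j<k$ there is an obstruction whose curves have length at most $(dK)^n$ on $X_j$.
\end{prop}

\begin{proof}
Suppose there is no such obstruction. Choose $L=2^{-\poly}$ so that $L\le\epsilon_0K^{-n}$ and $X_0$ is $L$-thick. Call $\delta$ {\it short at time $j$} if $\ell_j(\delta)<L$. Fewer than $n$ curves are short at any time, and none at time $0$. Apply (H3) to $X_{j+1}$ with the points of $f^{-1}(P)-P$ removed. This surface covers $X_j$, so
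\[
\frac1{\ell_{j+1}(\gamma)}\le b+\sum_{\delta\text{ short at time }j}\frac{M_{\gamma\delta}}{\ell_j(\delta)},
\qquad b=\frac{C_0(dn+1)}L .
\]
Iterating, we get
\begin{equation}\label{chains}
\frac1{\ell_k(\gamma)}\le b\sum\ \prod_{i=j}^{k-1}M_{\delta_{i+1}\delta_i}.
\end{equation}
The sum is over all chains of successive lifts $\delta_j,\dots,\delta_k=\gamma$, with $1\le j\le k$, in which $\delta_i$ is short at time $i$ for $j\le i<k$.

Consider a chain with $k-j\ge n$. Its first $n$ curves are all shorter than $\epsilon_0$ on $X_j$. They are therefore disjoint or equal, and two of them coincide. The curves between these two form a multicurve $\Gamma_0$, each element of which is a lift of an element of $\Gamma_0$. The multicurves of lifts of $\Gamma_0$ under $f,f^2,\dots$ thus form an increasing sequence. Within $n$ steps it reaches a stable multicurve $\Gamma$. This multicurve is determined by the first $n$ curves of the chain, and it contains $\delta_{j+n-1},\dots,\delta_k$. A lift $\delta'$ of $\delta$ has $\ell_j(\delta')\le K\ell_{j+1}(\delta')\le dK\ell_j(\delta)$. So the curves of $\Gamma$ have length at most $(dK)^n$ on $X_j$, and by assumption $M_\Gamma$ has spectral radius less than $1$.

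The entries of $M_\Gamma$ are at most $d$ and are multiples of $1/d!$. Hence $\det(\mathrm{Id}-M_\Gamma)\ge(d!)^{-n}$. By Cramer's rule, the coordinates of $v=(\mathrm{Id}-M_\Gamma)^{-1}\mathbf 1$ lie between $1$ and
\[
B=n\cdot n!\,(d+1)^n(d!)^n .
\]
Since $M_\Gamma v=v-\mathbf 1\le(1-1/B)v$, every entry of $M_\Gamma^t$ is at most $B(1-1/B)^t$.

For each $j$ there are at most $n$ choices of $\delta_j$. Since $\sum_\gamma M_{\gamma\delta}\le d$, the first $n-1$ steps have total weight at most $d^n$. The remaining steps contribute an entry of $M_\Gamma^{k-j-n+1}$. Summing over $j$, and including the chains with $k-j<n$, we obtain from \eqref{chains}
\[
1/\ell_k(\gamma)\le b\,(1+n^2d^n+nd^nB^2)\le2^\poly .\qedhere
\]
\end{proof}

\subsection{Short descriptions along the orbit}
Let $X$ be $\epsilon$-thick, with $\epsilon$ as above. Surround each cusp by the horocycle of length $1$. Outside the cusp neighborhoods, $X$ is covered by $O(n)$ balls of bounded radius and fewer than $n$ collars of width $O(1+\log(1/\epsilon))$. So any two of the horocycles are at distance at most $\Lambda=\poly$.

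Join one horocycle to each of the others by a shortest geodesic, and continue these geodesics into the cusps. Each of them realizes the distance from the first horocycle to all its later points. Hence they are simple and do not cross. They form a spider $S(X)$.

For a leg $a$ of any spider, let $\hat a$ be the boundary of its regular neighborhood. If $n\ge4$, this is a curve. Cutting by the twice-marked disk bounded by $\hat a$ shows that $i(a,\beta)\le i(\hat a,\beta)$ for every leg or curve $\beta$. The legs of $S(X)$ satisfy $\ell_X(\hat a)\le2\Lambda+2$. By (H4),
\begin{equation}\label{cross}
i(S(X),\gamma)\le ne^{\Lambda+1}\ell_X(\gamma),
\qquad
i(S(X),S)\le n^2e^{\Lambda+1}\max_{a\in S}\ell_X(\hat a)
\end{equation}
for every curve $\gamma$ and every spider $S$. If $n=3$, any two legs are disjoint and these estimates are not needed.

Construct a polygonal spider from the input, and let $\Psi_f$ be a recursion in its frame, computed in polynomial time. For a parameter $s$, let $\cR_s$ be the following graph. Its vertices are descriptions of recursions of size at most $s$. Two are adjacent if they are related by \eqref{move}, with $\varphi$ and $c$ of size at most $s$.

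\begin{prop}\label{walk}
There is $s=\poly$ with the following properties.
\begin{itemize}
\item[(a)] If $X$ is $\epsilon$-thick and within $\frac12\log K$ of $\sigma(X)$, then $f$ has a recursion $\Psi_X\in\cR_s$ in the frame of $S(X)$.
\item[(b)] If two such points $X,X'$ are within $\frac12\log K$ of each other, then $\Psi_X$ and $\Psi_{X'}$ are adjacent.
\item[(c)] $\Psi_f$ is adjacent to $\Psi_{X_0}$.
\end{itemize}
\end{prop}

\begin{proof}
(a) Let $Y$ be the surface $\sigma(X)$ with all of $f^{-1}(P)$ removed. It covers $X$. An edge of $f^{-1}(S(X))$, truncated at the lifted horocycles, has length at most $\Lambda$ on $Y$, and these horocycles have length at most $d$. So for a leg $a$ of $S(X)^\flat$, the curve $\hat a$ has a representative on $Y$ of length $O(dn(\Lambda+d))$. The inclusion of $Y$ in $\sigma(X)$ decreases lengths. Hence $\ell_X(\hat a)\le K\cdot\poly$. By \eqref{cross}, $i(S(X),S(X)^\flat)\le2^\poly$, and Lemma~\ref{spiders}(b) applies.

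(b) The legs of $S(X')$ have $\ell_X(\hat a)\le K(2\Lambda+2)$. By \eqref{cross} and Lemma~\ref{spiders}(a), the two frames differ by an automorphism of size $\poly$. After applying it, we have two recursions of size $\poly$ in the same frame. Lemma~\ref{conj} supplies $c$.

(c) For a leg $a$ of the input spider, $\hat a$ has a polygonal representative of Euclidean length $\poly$ which stays $2^{-\poly}$ away from $P$. By the Schwarz lemma, $\ell_0(\hat a)\le2^\poly$. Now argue as in (b).
\end{proof}

\subsection{The algorithm $A_1$}
Fix a model sphere with $n$ marked points, a spider on it, and a triangulation containing that spider. A frame identifies the model with $(S^2,P)$. Let $s=\poly$ be large enough. Starting with $\Psi=\Psi_f$, the algorithm repeatedly chooses one of two steps.
\begin{itemize}
\item[(I)] Guess a vertex $\Psi'$ of $\cR_s$ and elements $\varphi,c$ of size at most $s$. Verify that they make $\Psi'$ adjacent to $\Psi$. Replace $\Psi$ by $\Psi'$ and erase the other data.
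\item[(II)] Guess the normal coordinates, with at most $s$ bits each, of a multicurve $\Gamma$ in the model. If $\Gamma$ is an obstruction for $\Psi$, {\bf accept}.
\end{itemize}

Step (II) takes polynomial time. Indeed, (C2) gives a word $g$ for each component of $\Gamma$, and its exponent sums show which marked points it separates. The cycles of the permutation of $\Psi(g)$ correspond to the components of the preimage. The length of a cycle is the degree of the component, and the product of the sections along the cycle is its homotopy class. So conjugacy tests decide stability and give $M_\Gamma$. Finally, the spectral radius is at least $1$ if and only if $M_\Gamma v\ge v$ for some probability vector $v$, which is a linear program.

Thus $A_1$ uses polynomial space. Every $\Psi$ it visits is a recursion of $f$, so it accepts only if $f$ is obstructed.

Conversely, let $f$ be obstructed. By (H2), some $X_k$ is not $\epsilon$-thick. By Proposition~\ref{thick}, there is a least $j$ for which some obstruction $\Gamma$ has curves of length at most $(dK)^n$ on $X_j$. By the same proposition, $X_0,\dots,X_j$ are all $\epsilon$-thick. Proposition~\ref{walk} shows that
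\[
\Psi_f,\ \Psi_{X_0},\ \dots,\ \Psi_{X_j}
\]
is a path in $\cR_s$. By \eqref{cross}, $\Gamma$ crosses $S(X_j)$ at most $2^\poly$ times, so it can be guessed in step (II). This proves that $A_1$ is correct.

\section{Algorithm $A_2$: topological polynomials}

In this section $f$ is a topological polynomial, $n\ge4$, and $m=3n$.

\subsection{Lifting arcs}
An {\it arc} will now be an isotopy class of one of two kinds. A {\it leg} joins $\infty$ to another marked point. A {\it cut} joins $\infty$ to itself and has marked points on both sides. Arcs are {\it disjoint} if their interiors can be made disjoint. A set of pairwise disjoint arcs can be realized disjointly, and has fewer than $m$ elements.

The preimage of an arc $\alpha$ under $f^k$ consists of $d^k$ paths issuing from $\infty$, each mapped injectively to $\alpha$. Those which are legs or cuts are the {\it lifts} of $\alpha$ under $f^k$. If $\alpha'$ is one of them and $\beta$ is any arc, injectivity gives
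\begin{equation}\label{inter}
\sum_{\beta'}i(\alpha',\beta')\le i(\alpha,\beta),
\end{equation}
where $\beta'$ runs over the lifts of $\beta$ under $f^k$, counted with multiplicity. The same holds if $\alpha$ is a curve and $\alpha'$ is a lift of degree one.

Let $\cL$ be the directed graph whose vertices are the arcs, with one edge $\alpha\to\beta$ for each lift of $\alpha$ under $f$ isotopic to $\beta$. Paths of length $k$ correspond to lifts under $f^k$.

Let $W_0$ consist of the legs of a polygonal spider centered at $\infty$, together with the cuts which closely surround the individual legs. Let $w_k(\beta)$ be the number of paths of length $k$ from $W_0$ to $\beta$, and put $W_k=\{\beta:w_k(\beta)>0\}$. The arcs of $W_k$ are pairwise disjoint.

{\it Any two marked points of $\CC$ are separated by a cut of $W_k$.} Indeed, each component of the complement of the cuts of $W_0$ is a disk with at most one marked point. Each component of its preimage under $f^k$ then contains at most one point of $f^{-k}(P)$.

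Set
\[
I=1+\max_{0\le j\le4m}\ \sum_{\alpha\in W_0}\sum_\beta w_j(\beta)\,i(\alpha,\beta).
\]
By Lemma~\ref{compute}, $I\le2^\poly$. If $\alpha\in W_k$ and $\beta\in W_{k+j}$ with $0\le j\le 4m$, then \eqref{inter} bounds both $w_k(\alpha)\,i(\alpha,\beta)$ and $w_{k+j}(\beta)\,i(\alpha,\beta)$ by $I$. Call $\beta$ {\it heavy at time $k$} if $w_k(\beta)>I$. We have shown:
\begin{equation}\label{heavy}
\text{\it an arc heavy at time $k$ is disjoint from $W_t$ if }|t-k|\le4m.
\end{equation}
Every lift of an arc heavy at time $k$ is heavy at time $k+1$.

\subsection{Growing arcs}
A strongly connected component of $\cL$ is {\it growing} if one of its vertices has two outgoing edges within the component. Its vertices are {\it growing arcs}. Any other component is a simple cycle or a single vertex without loops. Put $t_0=4m(\lfloor\log_2I\rfloor+1)$.

\begin{lem}\label{growing}
\begin{itemize}
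\item[(a)] A growing arc is disjoint from all other growing arcs and from all Levy cycles. In particular, there are fewer than $m$ growing arcs.
\item[(b)] An arc $\beta$ is growing if and only if, for some $j\le4m$, at least two of its lifts under $f^j$ are isotopic to $\beta$.
\item[(c)] A growing arc in $W_k$ is disjoint from $W_t$ for all $t\ge k+t_0$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\beta$ be growing. There are closed paths $u,v$ at $\beta$ which agree up to some vertex and leave it by different edges. Then $uv$ and $vu$ are distinct closed paths of the same length $j$.

Let $\alpha$ be a growing arc or a curve of a Levy cycle. For some $a$, it has a lift under $f^a$, of degree one, which is isotopic to itself. Applying \eqref{inter} to $f^{aj}$ gives $2^a\,i(\alpha,\beta)\le i(\alpha,\beta)$. This proves (a).

By (a), the component of $\beta$ has fewer than $m$ vertices. So $u$ and $v$ can be chosen of length at most $2m$, and $j\le4m$. Conversely, a simple cycle has at most one closed path of each length at a given vertex. This proves (b).

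If $\beta\in W_k$, then $w_{k+jr}(\beta)\ge2^r$. Every $t\ge k+t_0$ is within $4m$ of a time $k+jr$ with $2^r>I$. Now (c) follows from \eqref{heavy}.
\end{proof}

The next lemma says that without growing arcs the weights increase slowly. This holds even though $W_k$ may keep changing.

\begin{lem}\label{slow}
Let $\cA$ be a set of arcs which contains $\alpha$ whenever it contains a lift of $\alpha$. Suppose that no growing arc of $\cA$ belongs to $W_0\cup\dots\cup W_t$. Then
\[
\sum_{\beta\in\cA}w_t(\beta)\le(t+1)\,mId\,(td+1)^{(m+1)^2}.
\]
\end{lem}

\begin{proof}
The sum counts the paths $\beta_0\to\dots\to\beta_t$ from $W_0$ to $\cA$. Such a path lies in $\cA$, so it meets no growing component. At most $mI$ paths end at an arc which is not heavy at time $t$. For any other path, let $k\ge1$ be the first time at which $\beta_k$ is heavy. For given $k$, there are at most $mId$ possibilities for $\beta_0\to\dots\to\beta_k$.

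From time $k$ on, the path is heavy. By \eqref{heavy}, any $m$ consecutive arcs of this part are pairwise disjoint. Two of them therefore coincide, and lie in a component which is a cycle.

The path meets fewer than $m$ such cycles. Indeed, by going around a cycle from the moment the path meets it, we find an arc of that cycle in $W_t$. Different cycles give different arcs, and $|W_t|<m$.

The path never returns to a component it has left. So after time $k$ it changes component at most $(m+1)^2$ times. A step inside a cycle is forced. Hence this part of the path is determined by at most $(m+1)^2$ pairs, each consisting of a time and a choice of lift.
\end{proof}

\subsection{The disks left by the growing arcs}
Let $G$ be a union of growing components, possibly empty, realized by disjoint arcs together with their endpoints. The components of $\CC-f^{-j}(G)$ are open disks, which we call {\it regions of level $j$}. In each region with at least two marked points, choose a closed disk containing those points in its interior. Let $\cD_j$ be the set of these disks, up to isotopy.

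A region with at most one marked point has only preimage components with at most one marked point. So $\cD_{j+1}$ consists of those components of preimages of disks of $\cD_j$ which contain at least two marked points.

Every arc of $G$ is a lift of an arc of $G$. Hence $G$ can be isotoped into $f^{-1}(G)$, and $f^{-j}(G)$ into $f^{-j-1}(G)$. The disks of $\cD_{j+1}$ thus lie, up to isotopy, inside those of $\cD_j$. The sum of $|D\cap P|-1$ over $D\in\cD_j$ strictly decreases until $\cD_{j+1}=\cD_j$. Therefore $\cD_j=\cD_n$ for all $j\ge n$.

Consequently each $D\in\cD_n$ is isotopic to a component of the preimage of a unique disk of $\cD_n$. This defines a self-map of $\cD_n$, with a degree attached to each disk. The {\it degree of a cycle} of this map is the product of these degrees.

\begin{lem}\label{disks}
If $f$ has a Levy cycle, then $\cD_n\ne\emptyset$. The boundaries of a cycle of degree one in $\cD_n$ form a Levy cycle.
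\end{lem}

\begin{proof}
By Lemma~\ref{growing}(a), a Levy cycle can be drawn off $G$. Its lifts under $f^n$ avoid $f^{-n}(G)$ and include a curve. The disk in $\CC$ bounded by that curve lies in a region of level $n$, which proves the first claim. For the second, we only need the boundaries to be curves. This holds because a disk containing all the marked points of $\CC$ has a connected preimage of degree $d$.
\end{proof}

Let $G_k$ be the union of the growing components which meet $W_0\cup\dots\cup W_k$.

\begin{prop}\label{key}
There is $t_*=\poly$ such that, for $G=G_k$ with some $k\le t_*$, all cycles of $\cD_n$ have degree one.
\end{prop}

\begin{proof}
Let $t_1\ge2n$ be a parameter, and put $t_*=(m+1)(t_0+m+t_1)$. The sets $G_k$ increase and have fewer than $m$ elements. So there is $k_0$, with $k_0+t_1\le t_*$, for which
\[
G:=G_{k_0-t_0-m}=G_{k_0+t_1}.
\]
Each arc of $G$ belongs to some $W_k$ with $k\le k_0-t_0$. By Lemma~\ref{growing}(c), $G$ is disjoint from $W_{k_0}$.

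Suppose that $\cD_n$ has a cycle of degree at least two. Let $\cA$ be the set of arcs which cannot be isotoped off the disks of this cycle. If an arc avoids these disks, so do its lifts. Also, $\cA$ contains no arc of $G$. Lemma~\ref{slow} therefore gives a number $Q$ with
\begin{equation}\label{Q}
\sum_{\beta\in\cA}w_t(\beta)\le Q\quad(t\le k_0+t_1),
\qquad \log Q\le\poly\cdot\log t_1 .
\end{equation}
We will show that $t_1=O(n^4(1+\log Q)^2)$. By \eqref{Q}, this is false once $t_1$ is a sufficiently large fixed polynomial in $N$, and the proposition follows.

\medskip
\noindent{\bf Case 1: the disks of the cycle contain a periodic critical point.}
Let its period be $q\le n$. The leg of $W_0$ ending at this point has at least $2^r$ lifts under $f^{qr}$ which end at the same point. They belong to $\cA$. Hence $2^{\lfloor t_1/n\rfloor}\le Q$, which is more than we need.

\medskip
\noindent{\bf Case 2: they contain no periodic critical point.}
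Realize the cuts of $W_{k_0}$ disjointly from each other and from $G$, taking parallel copies where necessary. Call their union $E$. For $j\ge n$, let $R_j$ be the union of the regions of level $j$ which correspond to the disks of the cycle. Let $T_j$ be the forest whose vertices are the components of $R_j-f^{-j}(E)$, and whose edges are the components of $f^{-j}(E)$ in $R_j$. It has one tree for each disk. Write $d_j$ for its path metric.

Each vertex contains at most one point of $f^{-j}(P)$. We may thus regard the marked and the critical points in $R_j$ as vertices, with distinct points giving distinct vertices. The map $f$ induces simplicial maps $T_{j+1}\to T_j$ which permute the trees cyclically. They are locally injective except at critical points.

An edge between two marked points of one tree separates them in $\CC$. It is therefore a cut in $\cA$, and a lift under $f^j$ of a cut of $W_{k_0}$. By \eqref{Q},
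\begin{equation}\label{diam}
d_j(p,p')\le Q\qquad(n\le j\le t_1)
\end{equation}
for all marked points $p,p'$ in the same tree.

Let $Z$ be the set of periodic marked points in the disks of the cycle. It meets every tree, is permuted by $f$, and contains no critical point. As the cycle has degree at least two, $T_j$ contains a critical point for $j>n$. Let $\rho_j\ge1$ be the least distance in $T_j$ from $Z$ to a critical point. A path realizing $\rho_j$ is mapped injectively by $f$ to a path between marked points. So $\rho_j\le Q$ for $n<j\le t_1$.

Put $\theta=8/7$. We claim that for each $j$ with $2n\le j\le t_1$, at least one of the following holds:
\begin{itemize}
\item[(i)] $\rho_j>\theta r$, where $r=\min(\rho_{j-n+1},\dots,\rho_j)$;
\item[(ii)] $d_j(z,z')>\theta\,d_{j-n}(f^nz,f^nz')$ for some $z,z'\in Z$ in the same tree.
\end{itemize}

Suppose both fail. Choose $z\in Z$ and a critical point $c$ with $d_j(z,c)=\rho_j\le\theta r$. The point $f^n(c)$ is in $Z$, so $f^n(c)=f^n(z')$ for some $z'\in Z$. Since $f^n$ permutes the trees, $z'$ is in the tree of $c$. As (ii) fails,
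\[
d_j(z,z')\le\theta\,d_{j-n}(f^nz,f^nc)\le\theta^2r .
\]
By the choice of $r$, the map $f^n:T_j\to T_{j-n}$ is isometric on the closed ball of radius $r$ about $z$. Let $\bar c$ and $\bar z'$ be the points of this ball nearest to $c$ and $z'$. Then
\[
d_j(c,\bar c)+d_j(z',\bar z')\le(\theta-1)r+(\theta^2-1)r=\tfrac{22}{49}\,r .
\]
The map $f^n$ does not increase distances and identifies $c$ with $z'$. So the images of $\bar c$ and $\bar z'$ are at most $\frac{22}{49}r$ apart, and hence so are $\bar c$ and $\bar z'$. It follows that $d_j(c,z')\le\frac{44}{49}r<\rho_j$. This contradicts the definition of $\rho_j$, and proves the claim.

Put $u=\log_\theta Q$. Let $\Pi_j$ be the product of $d_j(z,z')$ over ordered pairs of distinct points of $Z$ in the same tree. By \eqref{diam}, $1\le\Pi_j\le Q^{n^2}$. The map $f$ permutes these pairs and does not increase distances. Thus $\Pi_j$ is nondecreasing, and (ii) implies $\Pi_j>\theta\,\Pi_{j-n}$. Considering each residue class modulo $n$ separately, we see that (ii) holds for at most $n^3u$ values of $j$.

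If (i) holds for all $j$ from $a$ to $a'$, then induction gives $\rho_{a'}\ge\theta^{(a'-a+1)/n}$. Such a run therefore has length at most $nu$. Altogether,
\[
t_1-2n+1\le(n^3u+1)(nu+1),
\]
which is the required estimate.
\end{proof}

\subsection{The algorithm $A_2$}
\begin{itemize}
\item[(I)] Compute $W_0,\dots,W_{t_*}$.
\item[(II)] Test each of their arcs by Lemma~\ref{growing}(b). For a growing arc $\beta$, find its component: it consists of the arcs which can be reached from $\beta$, and from which $\beta$ can be reached, in fewer than $m$ steps. This gives $G_0,\dots,G_{t_*}$.
\item[(III)] For each nonempty $G_k$, find the curves in the boundary of a regular neighborhood of $G_k\cup\{\infty\}$, and lift them $n$ times. If the resulting multicurve contains a Levy cycle, {\bf output it} and halt.
\item[(IV)] Report that {\bf there is no Levy cycle}.
\end{itemize}

In every step, the iterated lifts of a disjoint system are stored as fewer than $m$ isotopy classes with binary multiplicities. Only $\poly$ successive lifts are taken. By Lemma~\ref{compute}, all coordinates have $\poly$ bits, and the running time is polynomial.

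The multicurve in step (III) is the boundary of $\cD_n$. If $f$ has a Levy cycle, take $k$ from Proposition~\ref{key}. By Lemma~\ref{disks}, $\cD_n$ is nonempty and so has a cycle. This cycle has degree one, which in particular forces $G_k\ne\emptyset$. Its boundary is a Levy cycle, so the algorithm halts in step (III). This proves that $A_2$ is correct.

\section{Concluding remarks}
\label{sec-remarks}

The graph $\cR_s$ also gives a bound for Problem (a) of \cite{BBY}.

\begin{thm}
Thurston equivalence of two unobstructed piecewise linear Thurston mappings with hyperbolic orbifolds is decidable in polynomial space.
\end{thm}

\begin{proof}
We may assume that the maps $f$ and $g$ have the same $d$ and $n$. Choose $K$, $\epsilon$ and $s$ to serve for both. We claim that $f$ and $g$ are equivalent if and only if $\Psi_f$ and $\Psi_g$ are connected in $\cR_s$. Savitch's theorem then finishes the proof.

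If they are connected, the maps have a common recursion and are equivalent. Conversely, an equivalence identifies the Teichm\"uller spaces, the pullback maps and the recursions of $f$ and $g$. By Proposition~\ref{thick} and (H2), the orbits $X_k$ and $X'_k$ of the two starting points are $\epsilon$-thick and have the same limit. For large $k$ they are within $\frac12\log K$ of each other. Proposition~\ref{walk} gives the path
\[
\Psi_f,\ \Psi_{X_0},\dots,\Psi_{X_k},\ \Psi_{X'_k},\dots,\Psi_{X'_0},\ \Psi_g.\qedhere
\]
\end{proof}

Our proofs also bound the obstructions themselves. An obstructed topological polynomial has a Levy cycle whose normal coordinates are at most $2^\poly$, since $A_2$ prints one. In general, a shortest accepting path of $A_1$ has at most $2^\poly$ steps, and each step multiplies word lengths by at most $2^\poly$. So an obstructed map with hyperbolic orbifold has an obstruction of word length at most $2^{2^\poly}$ in the frame of the input.

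We have not estimated the cost of approximating the coefficients of the rational map. The main question left open is the following.

\medskip
\noindent
{\bf Problem.} {\sl Is equivalence to a rational map decidable in polynomial time for all Thurston mappings?}

\medskip
\noindent
The proof of Theorem~\ref{mainpoly} uses two features of polynomials. Every preimage of an arc from $\infty$ again starts at $\infty$, and every obstructed map has a Levy cycle. Both fail for general Thurston mappings.

\end{document}
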